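\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\out}{\mathrm{Out}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\CV}{\mathcal{CV}}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Ht}{\mathcal H}
\newcommand{\PK}{\mathcal P_K}
\newcommand{\QN}{\mathcal Q_N}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
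\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hei}{ht}

\title[Spherical boundaries and the dualizing module of $\out(F_N)$]{Spherical boundaries, free quotients, and the dualizing module of $\out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simplicial boundary of Outer space is homotopy equivalent to a wedge of $(2N-3)$-spheres, and that the boundary of reduced Outer space is homotopy equivalent to a wedge of $(N-2)$-spheres. We use this to show that the homology of the reduced boundary is, up to a sign character, a quotient of the dualizing module of $\out(F_N)$, and that the two are isomorphic only when $N=2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dualizing modules and boundaries}

A group $\Gamma$ of type FP is a \emph{duality group} of dimension $d$ when $H^*(\Gamma;\Z\Gamma)$ is torsion-free and lives only in degree $d$. The module $H^d(\Gamma;\Z\Gamma)$ is then its \emph{dualizing module} \cite{BE}. Arithmetic groups and mapping class groups are virtual duality groups, and in both cases the proof has the same shape \cite{BS,Harer}. The group acts properly and cocompactly on a contractible manifold with boundary, the boundary has the homotopy type of a wedge of spheres, and Lefschetz duality identifies its homology with the dualizing module.

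Fix $N\geq2$. Bestvina and Feighn \cite{BF} proved that $\out(F_N)$ is a virtual duality group of dimension $2N-3$. We write $D$ for its dualizing module. Outer space $\CV_N$ is not a manifold, and their proof does not go through a boundary. There are two boundaries to consider: the simplicial boundary $\partial\FS_N$ of $\CV_N$, and the simplicial boundary $\partial\FS^r_N$ of reduced Outer space $\CV^r_N$. The second is homotopy equivalent to the boundary of Jewel space $\J_N$, which is a model for the Bestvina--Feighn bordification \cite{BSV,Vog24}.

\subsubsection{The theorem of Wade and Wasserman}
Let $\X_N$ and $\X^r_N$ be the spine and the reduced spine. In \cite{WW}, Cohen--Macaulay duality is used to express $D$ through the local cohomology of these spines, and to obtain isomorphisms
\begin{equation}\label{e:WW}
\begin{aligned}
H^k_c(\X_N;h_*(\CV_N)|_{\X_N})&\cong\tilde H_{3N-5-k}(\partial\FS_N),\\
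H^k_c(\X^r_N;h_*(\CV^r_N)|_{\X^r_N})&\cong\tilde H_{3N-5-k}(\partial\FS^r_N),
\end{aligned}
\end{equation}
where $h_*$ is the local homology sheaf. With constant coefficients, the left-hand sides would give $D$ in degree $2N-3$ and zero elsewhere. Wade and Wasserman leave open what the groups in \eqref{e:WW} are, and how exactly they are related to $D$.

\subsubsection{Earlier work on the two boundaries}
Br\"uck and Gupta \cite{BG} showed that $\partial\FS_N$ is $(N-2)$-connected and is homotopy equivalent to the $(2N-3)$-dimensional complex $\FF_N$ of free factor systems. Vogtmann \cite{Vog24} showed that $\partial\FS^r_N$ is $(N-3)$-connected. Question~1.1 of \cite{BG} asks for both homotopy types. Vogtmann asks whether $\partial\FS_N^r$ is a wedge of $(N-2)$-spheres, and how its homology compares with $D$.

It has since been suggested that $\partial\FS_N$ is a wedge of $(2N-3)$-spheres, in analogy with Rognes's connectivity conjecture. A handlebody version of this statement is due to Petersen and Wade \cite{PW}, and an $\mathrm{Aut}(F_N)$ version to Br\"uck, Miller and Piterman \cite{BMP}. For $\partial\FS_N$ itself, Br\"uck \cite{Bru} proved that its inclusion into a certain thickening is $(2N-3)$-connected, which reduces the problem to that thickening.

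\subsection{The homotopy types of the boundaries}

Our main theorem answers both homotopy questions.

\begin{thmA}\label{t:main}
Let $N\geq2$.
\begin{enumerate}[(1)]
\item $\partial\FS_N$ is homotopy equivalent to a nontrivial wedge of $(2N-3)$-spheres.
\item $\partial\FS^r_N$ and $\partial\J_N$ are homotopy equivalent to a nontrivial wedge of $(N-2)$-spheres.
\end{enumerate}
Hence the groups in \eqref{e:WW} are free abelian. The first is nonzero exactly when $k=N-2$, and the second exactly when $k=2N-3$.
\end{thmA}

Each half comes from a more precise statement. For a proper free factor system $\A$, let $\FF_N(\A)$ be the poset of proper free factor systems strictly above $\A$.

\begin{thmA}\label{t:CM}
If $\A$ has $k\geq0$ factors and corank $n$, then $\FF_N(\A)$ is homotopy equivalent to a wedge of $(2n+k-3)$-spheres. The complex $\FF_N$ is homotopy Cohen--Macaulay of dimension $2N-3$.
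\end{thmA}

The previous connectivity bound for $\FF_N(\A)$ was $\max(n+k-4,n-2)$, due to Br\"uck and Piterman \cite{BP}. Theorem~\ref{t:CM} raises it to $2n+k-4$.

For the reduced boundary we find a model which resembles the Tits building. Let $\QN$ be the poset of normal subgroups $K\lhd F_N$ such that $F_N/K$ is free of rank between $1$ and $N-1$, ordered by inclusion. It has dimension $N-2$.

\begin{thmA}\label{t:quot}
The map sending a free splitting to the subgroup generated by its vertex stabilizers is $\out(F_N)$-equivariant and induces a homotopy equivalence $\partial\FS^r_N\simeq\QN$.
\end{thmA}

\subsection{Comparison with the dualizing module}

By Theorem~\ref{t:main} each boundary has a single nonzero reduced homology group. We write
\[\St_N=\tilde H_{2N-3}(\partial\FS_N),\qquad \St^r_N=\tilde H_{N-2}(\partial\FS^r_N).\]
Let $C^r_*$ be the simplicial chain complex of the pair $(\FS^r_N,\partial\FS^r_N)$, which is spanned by marked graphs without separating edges. Let $\det$ be the character of $\out(F_N)$ given by its action on $\Lambda^NH_1(F_N)$.

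\begin{thmA}\label{t:dual}
Let $N\geq 2$.
\begin{enumerate}[(1)]
\item There is an $\out(F_N)$-equivariant surjection $D\otimes\det\to\St^r_N$. It is an isomorphism when $N=2$.
\item If $\Gamma<\out(F_N)$ is torsion-free and of finite index, then
\[\Ext^i_\Gamma(D,\St^r_N)\cong H_{3N-4-i}(C^r_*\otimes_\Gamma\Z)\]
for all $i$, whereas $\Ext^i_\Gamma(D,\St_N)=0$ for $i<N-1$.
\item If $N\geq3$, then $D\otimes\Q$ is isomorphic to neither $\St_N\otimes\Q$ nor $\St^r_N\otimes\Q$ as a module over any finite-index subgroup of $\out(F_N)$.
\end{enumerate}
\end{thmA}

\subsection{The methods and their sources}

To prove Theorem~\ref{t:CM} we equip graphs with height functions. The resulting cells are indexed by directed acyclic graphs, and we filter them by counting directed paths. Both ideas come from graph homology. Willwacher \cite{Wil2} and \v Zivkovi\'c \cite{Ziv} showed that the complex of directed acyclic graphs computes rational commutative graph homology. The path filtration is Kontsevich's, developed by Markl and Voronov \cite{MV}; see also \cite{Mer} for the reduction of the directed complex to graphs of low valence. Here we need a version for spaces of marked graphs of groups.

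To prove Theorem~\ref{t:quot} we map a splitting to a Cayley tree of $F_N/K$ and fold until a loop first dies. This is a form of the folding of Stallings and Skora \cite{Sta,Sko}, and we describe the folded tree by a thickening similar to the smoothing of Reeb graphs in \cite{dSMP}. The surjection in Theorem~\ref{t:dual} is a cap product with a cycle built from Penrose's signed count of edge colourings \cite{Pen}.

\subsection{Further questions}

Theorem~\ref{t:dual} rules out both boundaries as models for $D$ when $N\geq3$, but it does not supply another model. In Section~\ref{s:dual}, every locally finite top-dimensional cycle $w$ of $\CV_N^r$ gives a homomorphism $\Theta_w\colon D\to\St^r_N$.

\begin{question}
Do the maps $\Theta_w$ together separate the elements of $D$?
\end{question}

\subsection{The structure of this article}

Section~\ref{s:prelim} lists the results that we quote. Theorem~\ref{t:CM} is proved in Section~\ref{s:height} and Theorem~\ref{t:quot} in Section~\ref{s:fold}; these two sections are independent. In Section~\ref{s:dual} we prove Theorem~\ref{t:dual} and check that the wedges in Theorem~\ref{t:main} are nontrivial.

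\section{Posets and free splittings}\label{s:prelim}

\subsection{Poset preliminaries}

We give a poset $P$ the topological properties of its realization $|P|$. A space is \emph{$d$-spherical} if it is homotopy equivalent to a wedge of $d$-spheres, the empty set being the $(-1)$-sphere. A $(d-1)$-connected complex of dimension at most $d$ is $d$-spherical. We use three standard tools.

\emph{The Fiber Lemma} \cite{Qui}. A poset map $f\colon P\to P'$ is a homotopy equivalence if all $f^{-1}(P'_{\leq x})$ are contractible, or if all $f^{-1}(P'_{\geq x})$ are. A monotone retraction is a homotopy equivalence onto its image.

\emph{Homotopy colimits} \cite{WZZ}. The homotopy colimit of a diagram $(Y_x)_{x\in P}$ of contractible complexes projects to $|P|$ by a homotopy equivalence. If the $Y_x$ are subcomplexes of a CW complex $Y$, increasing with $x$, and for each cell of $Y$ there is a least $x$ such that $Y_x$ contains it, then the homotopy colimit is also equivalent to $Y$.

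\emph{McCord's theorem} \cite{McC}. Topologize the set $P$ by declaring the upward closed subsets to be open. The map $\mu\colon|P|\to P$ which sends the open simplex $x_0<\dots<x_m$ to $x_m$ is a weak homotopy equivalence. Two continuous maps $\alpha,\beta$ into $P$ with $\alpha\leq\beta$ pointwise are homotopic.

\subsection{Free splittings and free factor systems}

Write $F=F_N$. A \emph{free splitting} is a nontrivial minimal simplicial $F$-tree with trivial edge stabilizers, taken up to equivariant homeomorphism. Unless we subdivide it, it has no vertices of valence two. It has no nontrivial equivariant automorphisms. Free splittings form a poset $\FS_N$, where $T'\leq T$ if $T$ collapses onto $T'$. This is the face poset of a simplicial complex in which the vertices of the simplex $T$ are the edges of $T/F$.

The spine $\X_N$ consists of the free actions, or \emph{marked graphs}, and $\partial\FS_N$ is its complement. A superscript $r$ restricts to splittings for which $T/F$ has no separating edge.

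A \emph{free factor system} is a set $\A=\{[A_1],\dots,[A_k]\}$ of conjugacy classes of nontrivial subgroups with $F=A_1*\dots*A_k*F_n$. We call $n$ its \emph{corank}, we allow $k=0$, and we call $\A$ \emph{proper} if $\A\neq\{[F]\}$. Systems are ordered by containment of factors up to conjugacy, and $\FF_N=\FF_N(\emptyset)$. The nontrivial vertex stabilizers of a splitting $T$ form a proper system $\A(T)$. Put
\[\FS_N(\A)=\{T:\A(T)\geq\A\},\qquad\partial\FS_N(\A)=\{T:\A(T)>\A\}.\]

\begin{theorem}\label{t:known}
The following results are known.
\begin{enumerate}[(a)]
\item $\X_N$, $\X_N^r$, $\FS_N$ and $\FS^r_N$ are contractible \cite{CV,Hat}. So is $\FS_N(\A)$ for every proper $\A$ \cite[Theorem~C]{BG}.
\item For $T\in\partial\FS_N$, the poset $\{T'\in\X_N:T'>T\}$ is contractible \cite[Proposition~7.2]{BG}; see also \cite[Section~3.2]{WW}.
\item $\partial\J_N$ and $\partial\FS^r_N$ are homotopy equivalent and $(N-3)$-connected \cite{Vog24}.
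\end{enumerate}
\end{theorem}

The map $T\mapsto\A(T)$ reverses order and its fibers are the posets $\FS_N(\B)$. So, as in \cite{BG}, part (a) and the Fiber Lemma give
\begin{equation}\label{e:FF}
\partial\FS_N(\A)\simeq\FF_N(\A).
\end{equation}

\subsection{Complexes of nested blocks}

Let $A$ be a group and let $O$ be a free $A$-set with $m$ orbits. A \emph{block} is a subset of $O$ which has at least two elements and meets each orbit at most once. The complex $L(A,m)$ has a vertex for each $A$-orbit of blocks. A set of vertices spans a simplex if any two blocks in these orbits are nested or disjoint.

For $A$ trivial and $m\geq2$, deleting the vertex $O$ leaves a complex $L_0(m)$. This is the complex of rooted trees with $m$ leaves, which is a wedge of $(m-1)!$ spheres of dimension $m-3$ up to homotopy \cite{Vog90,RW}. The next lemma is also well known in the study of Dowling lattices, and we include a proof.

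\begin{lemma}\label{l:blocks}
For $m\geq1$, the complex $L(A,m)$ is $(m-2)$-spherical.
\end{lemma}

\begin{proof}
Let $\Pi(m)$ be the poset of $A$-invariant partitions of $O$ into blocks and singletons, with at least one block, ordered by coarsening. Send a simplex of $L(A,m)$ to the partition given by its maximal blocks. The preimage of $\Pi(m)_{\leq\pi}$ is a cone, with any block of $\pi$ as apex. Hence $L(A,m)\simeq\Pi(m)$.

The poset $\Pi(1)$ is empty. For $m\geq2$, fix $x\in O$ and let $M$ be the set of minimal elements of $\Pi(m)$ in which $x$ is not a singleton. Making the points of $Ax$ into singletons is a monotone retraction from $\Pi(m)-M$ onto a copy of $\Pi(m-1)$. For each $\pi\in M$ it restricts to an isomorphism $\Pi(m)_{>\pi}\to\Pi(m-1)$. Therefore $\Pi(m)$ is homotopy equivalent to the join of $\Pi(m-1)$ with the nonempty discrete set $M$, and we conclude by induction.
\end{proof}

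\section{Height functions and the unreduced boundary}\label{s:height}

Throughout this section $\A$ is a proper free factor system with $k$ factors and corank $n$.

\subsection{The space of height functions}

\begin{definition}
A \emph{directed splitting} is a splitting $T\in\FS_N(\A)$ with an invariant subdivision and an invariant orientation of the edges, such that the quotient graph $G$ has no directed cycle. We denote it by $G$ and call $T$ its \emph{underlying splitting}. A vertex of $G$ is \emph{heavy} if its group is nontrivial and \emph{light} otherwise. A light vertex is \emph{redundant} if it has exactly one incoming and one outgoing edge.
\end{definition}

Light vertices have valence at least two, by minimality. For a function $h$ on the vertices of $G$, the \emph{rise} of an edge $u\to v$ is $h(v)-h(u)$. Let $P_G$ be the set of functions, modulo constants, whose rises are nonnegative and sum to one. As $G$ is connected and has no directed cycle, $P_G$ is a convex polytope of dimension $|V(G)|-2$. Its faces are polytopes $P_{G/Z}$, where $Z$ is the set of edges whose rise vanishes on the face. Erasing the redundant vertices of $G$ gives a directed splitting $G'$ and an affine map $P_G\to P_{G'}$.

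Gluing the polytopes by these maps produces a CW complex $\Ht$, with one cell for each directed splitting without redundant vertices. Let $\partial\Ht$ be the subcomplex of cells whose underlying splitting lies in $\partial\FS_N(\A)$.

\begin{proposition}\label{p:model}
The space $\Ht$ is contractible, and $\partial\Ht\simeq\partial\FS_N(\A)$.
\end{proposition}

\begin{proof}
Let $\Ht_T$ be the subcomplex of cells whose underlying splitting is at most $T$. We show that each $\Ht_T$ is contractible. Taking homotopy colimits then gives $\Ht\simeq\FS_N(\A)$ and $\partial\Ht\simeq\partial\FS_N(\A)$.

A point of $\Ht_T$ is a piecewise linear function on $T/F$ of total variation one, up to adding a constant and weakly monotone reparametrization of the edges. Fix an oriented edge $e$ of $T/F$. At time $\lambda\in[0,1]$, multiply the function by $1-\lambda$, and insert at the start of $e$ two segments on which it goes up by $\lambda/2$ and then down by $\lambda/2$.

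This is continuous. Indeed, on $P_G\times[0,1]$ it lifts to a continuous map to $P_{G^+}$, where $G^+$ is obtained from $G$ by inserting the two segments, after re-expanding $e$ if it was collapsed. At time $0$ we have the identity, and at time $1$ a constant map.
\end{proof}

\subsection{Counting paths}

Call $G$ \emph{interior} if its vertex groups form the system $\A$. Such a graph has rank $n$ and $k$ heavy vertices. Attach an incoming \emph{leg} to each heavy vertex and each light source, and an outgoing leg to each heavy vertex and each light sink. The \emph{inputs} and \emph{outputs} of a vertex include its legs, so every vertex has at least one of each. Legs do not count as edges, and are ignored when we speak of valence, sources and sinks.

Let $\ell(G)$ be the number of legs, and let $p(G)$ be the number of directed paths from an incoming leg to an outgoing leg. The \emph{complexity} of $G$ is
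\[c(G)=(\ell(G),-p(G)),\]
ordered lexicographically. Erasing redundant vertices does not change it. Once they are erased, every vertex of valence at most two has a leg, so only finitely many graphs occur for each value of $\ell$. We may therefore list the complexities as an increasing sequence.

An edge is \emph{soft} if it is the only input of its head or the only output of its tail.

\begin{lemma}\label{l:complexity}
If $G$ and $G/e$ are interior directed splittings, then $c(G/e)\leq c(G)$, with equality if and only if $e$ is soft.
\end{lemma}

\begin{proof}
Let $e$ run from $u$ to $v$. These vertices are not both heavy. The legs of $G/e$ are those of $G$, with two exceptions. The incoming leg at $u$ is lost if $u$ is a light source and $v$ has an input other than $e$. Symmetrically, the outgoing leg at $v$ is lost if $v$ is a light sink and $u$ has an output other than $e$. In either case $\ell$ drops, and $e$ is not soft because a light source or sink has at least two edges.

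Otherwise the paths counted by $p(G)$ inject into those counted by $p(G/e)$. The additional paths are those which enter the merged vertex by an input of $v$ and leave it by an output of $u$. Since $G/e$ has no directed cycle, any such input and output extend to a path between legs. So additional paths exist exactly when $e$ is not soft.
\end{proof}

Suppose that a face $P_{G/Z}$ is interior. Then $Z$ is a forest, so the rises of its edges can be perturbed independently, and we can collapse these edges one at a time in any order. Thus
\begin{equation}\label{e:faces}
c(G/Z)\leq c(G),\quad\text{and the inequality is strict if $Z$ contains a non-soft edge.}
\end{equation}
In particular $\partial\Ht$, together with the interior cells of complexity at most $c$, is a subcomplex $\Ht_{\leq c}$.

\begin{lemma}\label{l:soft}
Let $G$ be interior without redundant vertices, and let $e$ be soft. Then $G/e$ is an interior directed splitting without redundant vertices. An edge of $G/e$ is soft if and only if it is soft in $G$.
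\end{lemma}

\begin{proof}
By symmetry assume that $e\colon u\to v$ is the only input of $v$. Then $v$ is light, and has at least two outgoing edges because it is not redundant. Any directed cycle in $G/e$ would lift to $G$. The merged vertex has the same inputs as $u$ and at least two outputs, so it is not redundant.

The description of the inputs shows that an edge is the only input of its head in $G/e$ exactly when it is so in $G$. Finally, an edge other than $e$ which leaves $u$ or $v$ is not the only output of its tail in either graph.
\end{proof}

It follows that the soft edges of $G$ form a forest, and that any subset of them can be collapsed. Collapsing all of them gives an interior directed splitting $\rho(G)$ of the same complexity with no soft edges. We call such splittings \emph{rigid}. In a rigid splitting, each light vertex is a source, is a sink, or has at least two incoming and two outgoing edges.

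\subsection{The filtration}

Fix a rigid $\Delta$. We describe the splittings $G$ with $\rho(G)=\Delta$.

Let $w$ be a vertex of $\Delta$ with group $A$, with $i$ incoming and $o$ outgoing edges. At a lift of $w$ to the tree, the incoming and outgoing edges form two free $A$-sets. To expand a single soft edge at $w$ is to pull a block of outgoing edges onto a new light vertex with one input, or a block of incoming edges onto a new light vertex with one output. Repeating this replaces the lift by a tree which merges below and branches above. Such a tree is determined by two invariant families of blocks, one incoming and one outgoing, in each of which any two blocks are nested or disjoint.

The only restriction is that we must not create a light vertex which has valence one or is redundant. Hence the expansions at $w$ are the simplices, including the empty one, of the following complex $L_w$.
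\begin{itemize}
\item If $w$ is heavy, then $L_w=L(A,i)*L(A,o)$.
\item If $w$ is a light source or sink, the block of all edges at $w$ is forbidden, and $L_w=L_0(\val w)$.
\item If $w$ is light with $i,o\geq2$, then the block of all incoming edges and the block of all outgoing edges give the same expansion. It is compatible with all the others, so $L_w$ is a cone.
\end{itemize}
Since $\Delta$ has no equivariant automorphisms, the splittings $G$ with $\rho(G)=\Delta$ correspond bijectively to the simplices of the join of the $L_w$. Put
\[L_\Delta=S^{|V(\Delta)|-3}*\mathop{\ast}_{w\in V(\Delta)}L_w.\]

\begin{proposition}\label{p:attach}
The complex $\Ht_{\leq c}$ is obtained from the preceding stage $\Ht_{<c}$ by attaching a cone on $L_\Delta$ for each rigid $\Delta$ of complexity $c$.
\end{proposition}

\begin{proof}
Glue the polytopes $P_G$ with $\rho(G)=\Delta$ along their faces $P_{G/Z}$, where $Z$ consists of soft edges. Choose a point $b$ in the interior of their common face $P_\Delta$. Each $P_G$ is the cone from $b$ on the union of its faces not containing $b$. These are the faces on which some non-soft edge has rise zero, so by \eqref{e:faces} they map to $\Ht_{<c}$. The remaining points make up exactly the open cells with $\rho(G)=\Delta$.

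The soft edges form a forest, so near $b$ the polytope $P_G$ is the product of $\R^{|V(\Delta)|-2}$ with an orthant whose coordinates are their rises. Radial projection from $b$ therefore identifies the base of the glued cone with $L_\Delta$.
\end{proof}

\begin{proposition}\label{p:conn}
Each $L_\Delta$ is $(2n+k-4)$-connected.
\end{proposition}

\begin{proof}
We may assume that every light vertex is a source or a sink, as otherwise $L_\Delta$ is a cone. Then $L_w$ is $(\val w-3)$-spherical if $w$ is light. By Lemma~\ref{l:blocks} the same holds if $w$ is heavy with $i,o\geq1$, while $L_w$ is $(\val w-2)$-spherical if $w$ is a heavy source or sink.

Let $s$ be the number of heavy sources and sinks. Since $\sum_w(\val w-2)=2n-2$, the join $L_\Delta$ is spherical of dimension
\[(|V(\Delta)|-2)+(2n-2)+s-1=2n-5+|V(\Delta)|+s.\]
Now $|V(\Delta)|+s$ is $k$ plus the total number of sources and sinks. The graph $\Delta$ has at least one source and one sink, so this dimension is at least $2n+k-3$.
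\end{proof}

\subsection{Free factor systems are Cohen--Macaulay}

\begin{proof}[Proof of Theorem~\ref{t:CM}]
By Propositions~\ref{p:attach} and~\ref{p:conn}, the pair $(\Ht,\partial\Ht)$ is $(2n+k-3)$-connected. Proposition~\ref{p:model} and \eqref{e:FF} then show that $\FF_N(\A)$ is $(2n+k-4)$-connected.

For a free factor system $\B$, set $\hei(\B)=\sum_{[B]\in\B}(2\operatorname{rank}B-1)$. Then
\[\hei(\{[F]\})-\hei(\A)=2n+k-1>0.\]
Applying this inside each factor of a system shows that $\hei$ is strictly increasing. So $\FF_N(\A)$ has dimension at most $2n+k-3$, and it is $(2n+k-3)$-spherical.

For arbitrary systems $\A<\B$, the closed interval $[\A,\B]$ is the product over $[B]\in\B$ of the intervals $[\A|_B,\{[B]\}]$ in the free groups $B$. Discard the factors which are single points. The proper part of each remaining factor is spherical of dimension $\hei(\{[B]\})-\hei(\A|_B)-2$. This was shown above when $B$ has rank at least two, and in rank one the proper part is empty.

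The proper part of a product of two bounded posets is homeomorphic to the suspension of the join of their proper parts \cite{Wal}. Hence the open interval $(\A,\B)$ is spherical of dimension $\hei(\B)-\hei(\A)-2$. This is Quillen's criterion \cite{Qui} for $\FF_N$ to be homotopy Cohen--Macaulay.
\end{proof}

Taking $\A=\emptyset$ in \eqref{e:FF} shows that $\partial\FS_N$ is $(2N-3)$-spherical.

\section{Free quotients and the reduced boundary}\label{s:fold}

\subsection{The fibers}

For a splitting $T$, let $K(T)$ be the normal subgroup generated by the vertex stabilizers, so that $F/K(T)\cong\pi_1(T/F)$. Fix $K\in\QN$ and put
\[\PK=\{T\in\FS_N:K(T)\subseteq K\},\qquad\partial\PK=\PK\cap\partial\FS_N.\]
The poset $\PK$ contains $\X_N$, and the inclusion is a homotopy equivalence by Theorem~\ref{t:known}(b) and the Fiber Lemma. So $\PK$ is contractible. The main step of this section is the following.

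\begin{proposition}\label{p:fiber}
The poset $\partial\PK$ is contractible.
\end{proposition}

Let $R$ be a Cayley tree of the nontrivial free group $Q=F/K$, with edges of length one. The group $F$ acts on $R$ through $Q$. For $T\in\PK$, let $E(T)$ be the space of equivariant maps from the vertices of $T$ to $R$, with the supremum metric. Vertex stabilizers act trivially on $R$, so $E(T)\cong R^{V(T/F)}$ is contractible. We extend each $f\in E(T)$ over the edges by constant speed geodesics. If $T'\leq T$, composing with the collapse map embeds $E(T')$ in $E(T)$.

\begin{lemma}\label{l:fold}
One can assign a splitting $S(f)\in\partial\PK$ to every $T\in\PK$ and $f\in E(T)$ so that:
\begin{enumerate}[(i)]
\item $S(f')\geq S(f)$ for all $f'$ in a neighbourhood of $f$ in $E(T)$;
\item $S$ is compatible with the embeddings $E(T')\subset E(T)$;
\item if $T\in\partial\PK$, then $S(f)\leq T$.
\end{enumerate}
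\end{lemma}

Informally, $S(f)$ is obtained by folding $T$ along $f$ at unit speed, and stopping as soon as a nontrivial element of $K$ becomes elliptic.

\subsection{Folding until a loop dies}

\begin{proof}[Proof of Lemma~\ref{l:fold}]
\emph{The stopping time.} For $1\neq g\in K$, let $\Min(g)\subset T$ be the axis of $g$, or its unique fixed vertex. As $g$ acts trivially on $R$, the image $f(\Min(g))$ is a compact subtree. Let $r_f(g)$ be the least radius of a closed ball containing it, and put
\[\tau=\tau(f)=\inf_{1\neq g\in K}r_f(g).\]
The number $2r_f(g)$ is a distance between two points of $f(V(T))$, which is a finite union of $Q$-orbits. These distances form a closed discrete subset of $\R$, so the infimum is attained. Balls in $R$ are convex, so $r_f(g)$ depends only on the images of vertices, and $\tau$ is a $1$-Lipschitz function of $f$. If $T\in\partial\PK$, then $\tau=0$.

\emph{Walls.} Define
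\[Z_f=\{(x,y)\in T\times R: d(f(x),y)\leq\tau\}.\]
This space deformation retracts onto the graph of $f$, so it is simply connected. Let $W=f(V(T))\cup V(R)$. Call $y\in R$ \emph{regular} if its distance to each point of $W$ differs from both $0$ and $\tau$, and \emph{singular} otherwise. The singular points form a closed, discrete, $Q$-invariant set containing $V(R)$.

Over each component of the regular set, the projection $Z_f\to R$ is a product. To see this, subdivide $T$ so that each edge maps into an edge of $R$. The vertices of the subdivision map into $W$. As $y$ moves through regular points, none of their images crosses $y$ or the boundary of the ball $B(y,\tau)$.

Let $Y$ be a nonempty, closed, discrete, $Q$-invariant set of regular points. A \emph{wall} is a set $C\times\{y\}$, where $y\in Y$ and $C$ is a component of $f^{-1}(B(y,\tau))$. The walls are disjoint and bicollared in $Z_f$, so their dual graph is an $F$-tree $S(f,Y)$. Enlarging $Y$ gives a tree which collapses onto this one. Call $Y$ \emph{full} if it meets every component of the regular set. Enlarging a full set only subdivides edges.

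\emph{The splitting $S(f)$.} Let $Y$ be full. We check three properties of $S(f,Y)$.

First, edge stabilizers are trivial. Suppose that $g\neq1$ preserves a wall $C\times\{y\}$. Then $g$ fixes $y$, so $g\in K$. It preserves the subtree $C$, so $\Min(g)\subseteq C$. The vertices of $\Min(g)$ have finitely many images, and these are all at distance less than $\tau$ from $y$ because $y$ is regular. This gives $r_f(g)<\tau$, a contradiction.

Second, vertex stabilizers lie in $K$. Each component of the complement of the walls projects into a component of $R-Y$. The latter is bounded, so has trivial stabilizer in $Q$. In particular $F$ fixes no vertex.

Third, the action is not free. Choose $g\neq 1$ in $K$ and $y\in R$ with $f(\Min(g))\subseteq B(y,\tau)$. Then $\Min(g)\times\{y\}$ is a connected $g$-invariant subset of $Z_f$. By the first point it does not lie in a wall, so it misses the walls, and $g$ fixes a vertex.

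We define $S(f)$ to be the minimal subtree of $S(f,Y)$. It is an element of $\partial\PK$ and does not depend on the full set $Y$.

\emph{Distances.} For a vertex $v$ of $T$, let $\hat v$ be the vertex of $S(f,Y)$ containing $(v,f(v))$. The distance from $\hat v$ to $\hat v'$ is the number of walls crossed an odd number of times by the path $(x,f(x))$, $x\in[v,v']$. This path crosses a wall over $y$ once for each edge of $[v,v']$ whose endpoints map to opposite sides of $y$. Two such crossings lie in the same wall exactly when all vertices between them map into $B(y,\tau)$.

The distances $d(\hat v,\hat v')$ are therefore determined by the following data, for $u\in V(T)$ and $y\in Y$:
\begin{equation}\label{e:data}
\text{the side of $y$ containing $f(u)$, and whether $d(f(u),y)<\tau(f)$.}
\end{equation}
In turn these distances determine the minimal subtree, since it lies in the span of the orbit of $\hat v$.

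\emph{Properties (i)--(iii).} Let $Y$ be full for $f$. By cocompactness, the distances between points of $W$ and points of $Y$ are bounded away from $0$ and from $\tau(f)$. Since $\tau$ is continuous, for $f'$ near $f$ the set $Y$ is still regular and the data \eqref{e:data} are unchanged. So $S(f)$ is the minimal subtree of $S(f',Y)$. Enlarging $Y$ to a full set for $f'$ shows that $S(f')$ collapses onto $S(f)$. This is (i).

A collapse $T\to T'$ maps $\Min(g)$ onto $\Min(g)$ and vertices onto vertices. So for $f\in E(T')$ it changes neither $\tau$ nor $W$, and it does not change the count of walls above. This is (ii).

If $T\in\partial\PK$, then $\tau=0$ and $Z_f$ is the graph of $f$. The walls are then points in the interiors of edges of $T$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:fiber}]
Let $\mathcal E$ be the homotopy colimit of the spaces $E(T)$ over $\PK$. It is glued from pieces $\sigma\times E(T_0)$, one for each simplex $\sigma=(T_0<\dots<T_m)$ of $|\PK|$. Let $\partial\mathcal E$ be the part lying over $|\partial\PK|$. The projections $\mathcal E\to|\PK|$ and $\pi\colon\partial\mathcal E\to|\partial\PK|$ are homotopy equivalences. In particular $\mathcal E$ is contractible.

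Give $\partial\PK$ McCord's topology. By (i) and (ii), the formula $(t,f)\mapsto S(f)$ defines a continuous map $S\colon\mathcal E\to\partial\PK$. By (iii) we have $S\leq\mu\pi$ on $\partial\mathcal E$, so $S|_{\partial\mathcal E}$ is homotopic to the weak equivalence $\mu\pi$. But $S|_{\partial\mathcal E}$ extends over $\mathcal E$, so it is null-homotopic. Hence $|\partial\PK|$ is weakly contractible, and so contractible.
\end{proof}

\subsection{The homotopy type of the reduced boundary}

\begin{proof}[Proof of Theorem~\ref{t:quot}]
Let $\mathcal N\subset\partial\FS_N$ be the poset of splittings for which $T/F$ is not a tree. Collapsing all separating edges is a monotone retraction $\mathcal N\to\partial\FS^r_N$, so the inclusion $\partial\FS^r_N\subset\mathcal N$ is a homotopy equivalence.

For $T\in\mathcal N$ the subgroup $K(T)$ is nontrivial and proper. Finitely generated free groups are Hopfian, so $K(T)\in\QN$. The map $\mathcal N\to\QN$ given by $T\mapsto K(T)$ is equivariant and reverses order. The preimage of $(\QN)_{\leq K}$ is $\partial\PK$, so the map is a homotopy equivalence by Proposition~\ref{p:fiber} and the Fiber Lemma.
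\end{proof}

By the Hopf property again, the rank of $F/K$ strictly decreases along a chain in $\QN$. So $\QN$ has dimension at most $N-2$. Together with Theorem~\ref{t:known}(c), this shows that $\partial\FS^r_N$ and $\partial\J_N$ are $(N-2)$-spherical. Only the nontriviality in Theorem~\ref{t:main} remains to be proved.

\section{The dualizing module of $\out(F_N)$}\label{s:dual}

\subsection{Graph complexes}

For a finite set $E$, write $\det E$ for the top exterior power of $\Z^E$. Let $C_*$ be the simplicial chain complex of $(\FS_N,\partial\FS_N)$. The group $C_j$ is the sum of the groups $\det E(G)$ over marked graphs $G$ with $j+1$ edges, and the boundary map collapses non-loop edges. The graphs without separating edges span the subcomplex $C^r_*$.

Both complexes lie in degrees $N-1$ to $3N-4$, with roses at the bottom and trivalent graphs at the top. By the previous two sections, the only homology of $C_*$ is $\St_N$ in degree $2N-2$, and the only homology of $C^r_*$ is $\St^r_N$ in degree $N-1$. In particular $\St^r_N$ is generated by the classes of roses, which form a single orbit up to sign.

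Let $\Gamma<\out(F_N)$ be torsion-free of finite index. Both complexes consist of finitely generated free $\Z\Gamma$-modules, so
\begin{equation}\label{e:hom}
H_i(\Gamma;\St_N)\cong H_{2N-2+i}(C_*\otimes_\Gamma\Z),\qquad
H_i(\Gamma;\St^r_N)\cong H_{N-1+i}(C^r_*\otimes_\Gamma\Z).
\end{equation}
The spine $\X^r_N$ has dimension $2N-3$, and by \cite{BF} its compactly supported cochains form a free resolution of $D=H_c^{2N-3}(\X^r_N)$. Applying $\Hom_\Gamma(-,M)$ to this resolution gives the chains of $\X_N^r/\Gamma$ with coefficients in $M$. Thus
\begin{equation}\label{e:ext}
\Ext^i_\Gamma(D,M)\cong H_{2N-3-i}(\Gamma;M)
\end{equation}
for every $\Gamma$-module $M$.

\subsection{Cap products}

A \emph{locally finite top cycle} is a family $w$ of elements $w(G)\in\det E(G)$, indexed by the trivalent marked graphs without separating edges, whose formal sum has boundary zero. The $\Gamma$-invariant ones form the group $H_{3N-4}(C^r_*\otimes_\Gamma\Z)$.

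We use the cubical structure on $\X^r_N$ \cite{HV,CoV}. It has a cube $(G,\Phi)$ for each forest $\Phi\subset G$, oriented by a generator $o$ of $\det E(\Phi)$. Its facets are $(G,\Phi-e)$ and $(G/e,\Phi/e)$ for $e\in\Phi$. In a top-dimensional cube, $G$ is trivalent and $\Phi$ is a maximal tree. For such a cube write $w(G)=o\wedge z$ with $z\in\det E(G/\Phi)$, and send the dual cochain to the class $[z]\in\St^r_N$.

\begin{lemma}\label{l:cap}
This defines a homomorphism $\Theta_w\colon D\to\St^r_N$, and $g\,\Theta_w(x)=\Theta_{gw}(gx)$ for $g\in\out(F_N)$.
\end{lemma}

\begin{proof}
We must show that the coboundary of each codimension-one cube $(G,\Phi)$, oriented by $o$, is sent to zero. There are two types.

In the first, $G$ is trivalent and $\Phi$ is a spanning forest with two components. The adjacent top cubes are obtained by adding to $\Phi$ an edge joining the components. Writing $w(G)=o\wedge z$, the coboundary is sent to $\pm[\partial z]=0$.

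In the second, $G$ has a single $4$-valent vertex and $\Phi$ is a maximal tree. The adjacent top cubes come from the blow-ups of that vertex. The coboundary is sent to $\pm[z]$, where $o\wedge z$ is the $G$-component of $\partial w$, and this component is zero. Equivariance is clear from the definition.
\end{proof}

\subsection{Cycles from edge colourings}

Fix an orientation of $H_1(F;\R)$. The cellular chain complex of a marked graph $G$ gives an isomorphism
\[\det E(G)\otimes\Lambda^NH_1(G)\cong\det\bigl(V(G)\sqcup\{\text{half-edges}\}\bigr).\]
So if $G$ is trivalent, a choice of cyclic order at each vertex determines a generator of $\det E(G)$. Reversing one cyclic order changes its sign.

Suppose that a $4$-valent vertex has half-edges $a,b,c,d$. Consider the blow-up with new edge $e$ and cyclic orders $(a,b,e)$ and $(e,c,d)$, and the two others obtained by cyclically permuting $a,b,c$. These three induce the same generator when $e$ is collapsed. This is the usual identification of the cycle condition with the IHX relation \cite{CoV}.

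Let $P\subset H_1(F;\mathbb F_2)$ be a plane, and choose a cyclic order on the three nonzero elements of $P^*$. Each edge of a marked graph has a \emph{colour} in $P^*$, namely the functional giving its coefficient in a cycle. The colours at each vertex sum to zero, and separating edges have colour zero.

For $G$ trivalent, put $w_P(G)=0$ if some edge has colour zero. Otherwise the three colours at each vertex are distinct, so they give a cyclic order there, and we let $w_P(G)$ be the resulting generator. As $G$ has an even number of vertices, this does not depend on the order chosen on $P^*$. We have $gw_P=\det(g)\,w_{gP}$.

\begin{lemma}\label{l:penrose}
Each $w_P$ is a locally finite top cycle, both for $C^r_*$ and for $C_*$. The $w_P$ are linearly independent, and $\sum_Pw_P(G_0)$ generates $\det E(G_0)$ for some marked graph $G_0$.
\end{lemma}

\begin{proof}
Take a marked graph with one $4$-valent vertex and all other vertices trivalent. If some edge has colour zero, or if $a,b,c,d$ all have the same colour, then $w_P$ vanishes on all three blow-ups.

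Otherwise we may assume that $a,b,c,d$ have colours $x,x,y,y$ with $x\neq y$. Put $z=x+y$. In one blow-up the new edge has colour zero. In the other two, the colours at the new vertices read $(x,y,z),(z,x,y)$ and $(y,x,z),(z,x,y)$. These contribute with opposite signs, so $\partial w_P=0$.

The planes with $w_P(G)\neq0$ correspond to the proper $3$-edge-colourings of $G$ up to permuting colours: the nonzero elements of $P$ are the three two-coloured subgraphs. The theta graph of rank two has one such colouring. Replacing a vertex by a triangle raises the rank by one and preserves the number of colourings. So there is a marked graph $G_0$ of rank $N$ on which exactly one $w_P$ is nonzero, and its value there is a generator. Since $\out(F_N)$ is transitive on planes, evaluating on translates of $G_0$ proves independence.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:dual}}

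Every finite-index subgroup of $\out(F_N)$ contains a torsion-free finite-index subgroup $\Gamma$ which acts trivially on $H_1(F;\Z/4)$. Such a subgroup fixes every $w_P$. The top homology of $C_*\otimes_\Gamma\Z$ and of $C^r_*\otimes_\Gamma\Z$ therefore has rank at least
\begin{equation}\label{e:planes}
(2^N-1)(2^{N-1}-1)/3,
\end{equation}
which is the number of planes.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Sphericity was proved in Sections~\ref{s:height} and~\ref{s:fold}. By \eqref{e:hom} and \eqref{e:planes}, both $\St_N$ and $\St^r_N$ are nonzero. The last assertion follows from \eqref{e:WW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dual}]
(1) The cycle $w=\sum_Pw_P$ satisfies $gw=\det(g)w$, so $\Theta_w$ is an equivariant map $D\otimes\det\to\St^r_N$. Evaluating on a top cube of $G_0$ shows that its image contains the class of a rose. It then contains every such class, so $\Theta_w$ is onto.

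When $N=2$, the cycle $w$ is a generator on every theta graph. The relations of the second type in Lemma~\ref{l:cap} identify, up to sign, the two generators of $D$ lying over each rose. Those of the first type then become the boundaries of theta graphs. This is the presentation of $\St^r_2$ given by $C^r_*$, so $\Theta_w$ is an isomorphism.

(2) Combine \eqref{e:hom} and \eqref{e:ext}. This gives the first isomorphism, and it gives
\[\Ext^i_\Gamma(D,\St_N)\cong H_{4N-5-i}(C_*\otimes_\Gamma\Z).\]
The right-hand side vanishes when $4N-5-i>3N-4$, that is, when $i<N-1$.

(3) It suffices to treat a subgroup $\Gamma$ which fixes every $w_P$, as above. By \eqref{e:ext} and Bieri--Eckmann duality,
\[\Hom_\Gamma(D,D\otimes\Q)\cong H_{2N-3}(\Gamma;D\otimes\Q)\cong H^0(\Gamma;\Q)=\Q.\]
The same computation as in (2) gives $\Hom_\Gamma(D,\St_N\otimes\Q)=0$. It also shows that $\Hom_\Gamma(D,\St^r_N\otimes\Q)$ has dimension at least \eqref{e:planes}, which is at least $7$ when $N\geq3$. So neither module is isomorphic to $D\otimes\Q$.
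\end{proof}

\begin{remark}[Related work]
Theorem~\ref{t:main}(1) implies that $H_j(C_*\otimes_\Gamma M)=0$ for $j<2N-2$, for every torsion-free subgroup $\Gamma<\out(F_N)$ and every $\Gamma$-module $M$. For the full group with rational coefficients, trivial or twisted by $\det$, degree bounds of this kind go back to Willwacher \cite{Wil1}. Theta graphs of rank $N$ are the only obstruction found in \cite{Bru}. They also appear in Proposition~\ref{p:conn}: when $\A=\emptyset$, the rigid graphs which contribute in the lowest dimension are exactly those with one source, one sink and no other vertex.
\end{remark}

\end{document}
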